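\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{pro}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand\av{\operatorname{av}}
\renewcommand\div{\operatorname{div}}
\newcommand\RR{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\allowdisplaybreaks

\title[Heat kernels for arbitrary nonnegative potentials]{Two-sided heat kernel and Green function estimates for Schr\"odinger operators with arbitrary nonnegative potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine, up to the constants in the exponent, the Dirichlet heat kernel of $-\div A\nabla+V$ for every open subset of $\RR^n$, every locally integrable $V\ge 0$ and every real symmetric uniformly elliptic $A$. The exponent is found by counting steps whose sizes are limited by a Wiener integral. For $n\ge3$ we deduce two-sided bounds for the Green function, which Shen obtained on $\RR^n$ for reverse H\"older potentials. The proofs rest on a global Fefferman-Phong inequality that holds for all potentials.
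\end{abstract}

\maketitle

\begin{quote}
{\footnotesize\tableofcontents}
\end{quote}

\section{Introduction and main results}

Let $n\ge1$, let $\Omega\subset\RR^n$ be open, and let $V\ge0$ be locally integrable on $\Omega$. Fix $\mu\ge1$ and a measurable real symmetric matrix function $A$ on $\RR^n$ with $\mu^{-1}\le A\le\mu$. The heat kernel of $H=-\div A\nabla+V$, with the Dirichlet condition, satisfies
\begin{equation}\label{eq:gauss}
0\le p_t(x,y)\le Ct^{-n/2}e^{-c|x-y|^2/t}.
\end{equation}
This bound sees neither the potential nor the boundary. One would like to know the true size of $p_t$ and of the Green function $G=\int_0^\infty p_t\,dt$.

For $G$ there is an answer when $\Omega=\RR^n$, $n\ge3$, $A=I$ and $V$ lies in the reverse H\"older class $B_q$ with $q\ge n/2$. Write $\av_E$ for the mean value on $E$ and define $m$ by $1/m(x)=\sup\{r\,;\,r^2\av_{B(x,r)}V\le1\}$. Shen \cite{Sh1,Sh2} proved the Fefferman-Phong inequality $\int m^2u^2\le C\int|\nabla u|^2+Vu^2$ and the estimate
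\begin{equation}\label{eq:shen}
c\,|x-y|^{2-n}e^{-Cd_m(x,y)}\le G(x,y)\le C|x-y|^{2-n}e^{-cd_m(x,y)},
\end{equation}
where $d_m$ is the Agmon distance of the metric $m(z)|dz|$. Auscher and Ben Ali \cite{AB} extended his $L^p$ theory to all $q>1$. They worked cube by cube, and observed that it is unclear what should replace $m$ when $q<n/2$.

We give a replacement which makes sense for all $V$ and $\Omega$, and which controls the kernels from both sides. For a ball $B=B(z,r)$ put
$$
\kappa(z,r)=r^{2-n}\inf_f\bigg\{\int_{\RR^n}\big(|\nabla f|^2+r^{-2}f^2\big)+\int_{B\cap\Omega}V(1-f)^2\bigg\},
$$
where $f\in H^1(\RR^n)$ equals $1$ almost everywhere on $B\setminus K$ for some compact $K\subset\Omega$. When $V=0$, this is the capacity density of the complement of $\Omega$. Given a threshold $\delta\in(0,1]$, set
$$
W(z,r)=\int_0^r\kappa(z,s)\,\frac{ds}s,\qquad R(z)=\sup\{r>0\,;\,W(z,100r)\le\delta\}.
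$$
We take $R(z)=0$ if there is no such $r$ or if $z\notin\Omega$. The value $R(z)=\infty$ is allowed.

For $0<\ell\le\infty$, an \emph{$\ell$-chain} with $N$ steps is a sequence $z_0,\dots,z_N$ such that
$$
|z_i-z_{i-1}|\le\min\big(R(z_{i-1}),R(z_i),\ell\big),\qquad 1\le i\le N.
$$
Let $d_\ell(x,y)$ be the least number of steps of an $\ell$-chain from $x$ to $y$, and $d=d_\infty$. Let $N_\ell(x,y)$ be the same minimum over the $\ell$-chains that contain a point where $R\ge\ell$. These numbers are infinite if there is no such chain. Finally, set
$$
D(t,x,y)=\inf_{0<\ell\le\sqrt t}\bigg(\frac t{\ell^2}+\frac{\ell^2N_\ell(x,y)^2}{t}\bigg).
$$

\begin{theo}\label{th:1}
There is $\delta_0>0$, depending only on $n$ and $\mu$, such that for $0<\delta\le\delta_0$, all $t>0$ and all $x,y\in\Omega$,
\begin{equation}\label{eq:main}
t^{-n/2}e^{-CD(t,x,y)}\le p_t(x,y)\le Ct^{-n/2}e^{-cD(t,x,y)}.
\end{equation}
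The constants $c,C>0$ depend only on $n,\mu,\delta$, and not on $V$ or $\Omega$.
\end{theo}

Here, $p_t$ is the pointwise version of the kernel described in Section \ref{sec:def}. The first term in $D$ is the price of staying for a time $t$ in a region of size $\ell$. The second is the Gaussian price of a journey of $N_\ell$ steps. Since $D$ may be infinite, the theorem also says where the kernel vanishes. For $V=0$ and $\Omega=\RR^n$, $D$ is comparable to $1+|x-y|^2/t$ and \eqref{eq:main} is Aronson's theorem \cite{Ar}. As in that theorem, the constants in the two exponents differ, and we do not identify them.

Let us compare with earlier results. Kurata \cite{Ku} proved upper bounds for $V\in B_{n/2}$. Raich and Tinker \cite{RT} used the inequalities of \cite{AB} to prove upper bounds for $V\in A_\infty$, and obtained lower bounds for $V\in B_\infty$. Two-sided bounds are known for potentials comparable to suitable radial profiles \cite{Z,CW,BK}, for potentials that leave the kernel comparable to the free one \cite{BDS}, and for $V=0$ in inner uniform domains \cite{GS}. In their own settings, several of these are more precise than \eqref{eq:main}. For general data, there are upper bounds for solutions in terms of Wiener integrals \cite{Ma,DM} and for eigenfunctions in terms of the landscape function \cite{ADFJM}. To our knowledge, matching upper and lower bounds were not known for general potentials, nor for the Laplacian on a general open set.

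For the Green function the statement is simpler.

\begin{theo}\label{th:2}
Let $n\ge3$ and $0<\delta\le\delta_0$. For distinct $x,y\in\Omega$,
$$
c\,|x-y|^{2-n}e^{-Cd(x,y)}\le G(x,y)\le C|x-y|^{2-n}e^{-cd(x,y)},
$$
with constants depending only on $n,\mu,\delta$.
\end{theo}

This contains \eqref{eq:shen} for $V\in B_q$, $q\ge n/2$, and its version with real symmetric coefficients from \cite{MP}. Shen's other inequality also holds without any hypothesis.

\begin{theo}\label{th:3}
For $0<\delta\le1$ and $u\in C_0^\infty(\Omega)$,
\begin{equation}\label{eq:FP}
\int_\Omega\frac{u^2}{R^2}\le C(n,\delta)\int_\Omega|\nabla u|^2+Vu^2.
\end{equation}
\end{theo}

When $V=0$ and $\kappa$ is bounded below at all boundary points and all scales, $R$ is at most a multiple of the distance to the boundary. Then \eqref{eq:FP} is Ancona's form of Hardy's inequality \cite{An}.

We record two consequences. Since $D$ does not involve $A$, the first is a stability result on arbitrary open sets.

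\begin{cor}\label{cor:1}
Let $H'=-\div A'\nabla+V'$ be a second operator on $\Omega$, with $\mu^{-1}\le A'\le\mu$ and $V'\ge V/\mu$. Its heat kernel satisfies
$$
t^{n/2}p'_t(x,y)\le C\big(t^{n/2}p_t(x,y)\big)^{c},
$$
with $c,C>0$ depending only on $n$ and $\mu$.
\end{cor}

The second removes capacities for the potentials considered in \cite{AB}.

\begin{cor}\label{cor:2}
Let $\Omega=\RR^n$ and $V\in A_\infty=\cup_{q>1}B_q$. For small $\delta$, the three theorems hold with $R$ replaced by
$$
\widetilde R(z)=\sup\bigg\{r>0\,;\,\int_0^{100r}s\,\av_{B(z,s)}V\,ds\le\delta\bigg\}.
$$
The bound on $\delta$ and the constants now also depend on the $A_\infty$ constant of $V$.
\end{cor}

The difficulty in all this is that $R$, unlike $1/m$, does not vary slowly. A thin closed tube can have negligible capacity in every large ball and still confine the heat inside it. Moreover, $d$ cannot be replaced by the Agmon distance of $1/R$ (Remark \ref{rem:agmon}). The proofs use the following ingredients.

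1) A comparison between $W(z,r)$ and the heat lost from $z$ by the time $r^2$. Capacities of potentials and their Wiener integrals come from the work of Maz'ya and of Dal Maso and Mosco \cite{Ma,DM}. See \cite{MS} for their use in spectral theory.

2) Inequality \eqref{eq:FP}, derived from a pointwise inequality in the spirit of \cite{Ha}.

3) A combinatorial lemma: along a chain without shortcuts, the total decrease of $\log R$ is at most the number of steps.

4) For the lower bound, the classical chaining argument \cite{FS}, followed by analyticity in time. The latter is familiar from upper bounds \cite{CS}.

5) For the upper bound, the exponential weights of Agmon and Davies \cite{Da}. We use them only during one short time interval, whose length depends on the starting point, and then iterate.

\section{Definitions of the Schr\"odinger operator}\label{sec:def}

Functions are real-valued. Let $L=-\div A\nabla$ on $\RR^n$, with heat kernel $p^0_t$. We use three classical facts \cite{Ar,FS,Mo}, whose constants depend only on $n$ and $\mu$. First, $p^0_t$ is continuous and symmetric, $\int p^0_t(x,y)\,dy=1$, and
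\begin{equation}\label{eq:aronson}
c\,t^{-n/2}e^{-C|x-y|^2/t}\le p^0_t(x,y)\le Ct^{-n/2}e^{-c|x-y|^2/t}.
\end{equation}
Second, the Dirichlet heat kernel $p^B$ of $L$ in $B=B(z,3r)$ satisfies
\begin{equation}\label{eq:dirichlet}
p^B_s(z,z')\ge c\,r^{-n}\qquad\text{if }|z-z'|\le2r\text{ and }r^2/4\le s\le r^2.
\end{equation}
Third, if $f\ge0$ and $(\partial_s+L)f\le0$ in a cylinder $Z_r=(t-r^2,t]\times B(z,r)$, then
\begin{equation}\label{eq:moser}
\sup\nolimits_{Z_{r/2}}f^2\le C\av_{Z_r}f^2.
\end{equation}

For a bounded potential $U\ge0$ on $\RR^n$, the operator $L+U$ has a continuous heat kernel, given by the Feynman-Kac formula
\begin{equation}\label{eq:FK}
p^U_t(x,y)=p^0_t(x,y)\,\mathbb E\Big[\exp\Big(-\int_0^tU(X_s)\,ds\Big)\Big].
\end{equation}
Here $X$ is the diffusion generated by $L$, conditioned to go from $x$ to $y$ in time $t$.

In general, $H$ is the operator of the form
$$
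Q(u)=\int_\Omega A\nabla u\cdot\nabla u+Vu^2,\qquad u\in H^1_0(\Omega),\ V^{1/2}u\in L^2(\Omega).
$$
Let $K_j$ be increasing compact subsets of $\Omega$ whose interiors cover $\Omega$. Let $V_j=V$ on $K_j$ and $V_j=\infty$ elsewhere, and define
\begin{equation}\label{eq:def}
p_t(x,y)=\lim_{j\to\infty}\lim_{k\to\infty}p_t^{\min(V_j,k)}(x,y).
\end{equation}
Both limits are monotone. By monotone convergence of forms \cite{Si}, $p_t$ is a kernel of $e^{-tH}$. At every point it is given by \eqref{eq:FK}, with $U=V$ and the expectation restricted to paths in $\Omega$.

\emph{Until Section \ref{sec:general}, we assume that $\Omega=\RR^n$ and that $V$ is bounded.} No constant will depend on this bound. Since $\kappa(z,r)\le Cr^2\|V\|_\infty$, the function $W$ is finite and continuous, and $R$ is upper semicontinuous and bounded below by a positive number. Also, $r^n\kappa(z,r)$ is nondecreasing in $r$, so that
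\begin{equation}\label{eq:kW}
\kappa(z,r)\le CW(z,2r).
\end{equation}

\section{Wiener integrals and loss of heat}

For bounded $U\ge0$, set
$$
v^U_t(z)=1-e^{-t(L+U)}1(z)=\int\big(p^0_t-p^U_t\big)(z,z')\,dz',
$$
and write $v_t=v^V_t$. This quantity is nondecreasing in $t$ and in $U$, and $e^{-sL}v^U_t\le v^U_{t+s}$. Hence \eqref{eq:aronson} gives, for $K\ge1$,
\begin{equation}\label{eq:super}
\av_{B(z,K\sigma)}v_t^U\le C_K\,v^U_{t+\sigma^2}(z).
\end{equation}

\begin{lem}\label{lem:wiener}
\begin{enumerate}
\item For every $K\ge1$, we have $v_{r^2}(z)\ge c_K\min(1,W(z,Kr))$.
\item If $U=V\one_{B(z,r)}$, then $v^U_{r^2}(z)\le CW(z,2r)$.
\end{enumerate}
\end{lem}

\paragraph{\bf Proof} We first note that, for $B=B(z,s)$ and $u\in H^1(B)$,
\begin{equation}\label{eq:mazya}
s^{n-2}\kappa(z,s)\,(\av_Bu)^2\le C\int_B|\nabla u|^2+Vu^2.
\end{equation}
Indeed, if $a=\av_Bu\ne0$, then $1-u/a$ has mean zero on $B$. By Poincar\'e's inequality it has an extension $f$ with $\int|\nabla f|^2+s^{-2}f^2\le Ca^{-2}\int_B|\nabla u|^2$. Use this $f$ in the definition of $\kappa$.

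Let $u_s=e^{-sH}1$. The bounded function $1-u_s^2$ vanishes at $s=0$ and satisfies
$$
(\partial_s+L)(1-u_s^2)=2\big(A\nabla u_s\cdot\nabla u_s+Vu_s^2\big)
$$
in the weak sense. By the maximum principle, it dominates the Duhamel integral of the right hand side. We put $s=r^2-\sigma^2$ in this integral and use \eqref{eq:aronson} and \eqref{eq:mazya}:
\begin{align*}
2v_{r^2}(z)\ge1-u_{r^2}(z)^2&\ge c_K\int_0^r\sigma^{1-n}\int_{B(z,K\sigma)}\big(|\nabla u_{r^2-\sigma^2}|^2+Vu_{r^2-\sigma^2}^2\big)\,d\sigma\\
&\ge c_K\int_0^r\kappa(z,K\sigma)\big(\av_{B(z,K\sigma)}u_{r^2-\sigma^2}\big)^2\,\frac{d\sigma}\sigma.
\end{align*}
By \eqref{eq:super}, either $v_{r^2}(z)\ge1/(2C_K)$, or all these averages are at least $1/2$. This proves item 1.

For item 2 and $0<\sigma\le r$, let $U_\sigma=V\one_{B(z,\sigma)}$ and
$$
w_\sigma=\int_0^\infty e^{-s}\,e^{-s\sigma^2(L+U_\sigma)}1\,ds.
$$
Then $w_r\le w_\sigma$, and $f=1-w_\sigma\in H^1(\RR^n)$ solves $(L+\sigma^{-2})f=U_\sigma(1-f)$. Thus $f$ minimizes $\int A\nabla f\cdot\nabla f+\sigma^{-2}f^2+U_\sigma(1-f)^2$. Testing the equation against $f$ shows that the minimum is $\int U_\sigma w_\sigma$. The measure $\nu=Uw_r\,dx$ therefore satisfies
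$$
\nu(B(z,\sigma))\le\int U_\sigma w_\sigma\le\mu\,\sigma^{n-2}\kappa(z,\sigma),\qquad0<\sigma\le r,
$$
and it is carried by $B(z,r)$. Since $1-w_r=(L+r^{-2})^{-1}\nu$, \eqref{eq:aronson} gives
$$
1-w_r(z)\le C\int_0^\infty\nu(B(z,\sigma))\,\sigma^{1-n}e^{-c\sigma/r}\,d\sigma\le CW(z,r)+C\kappa(z,r).
$$
We conclude with \eqref{eq:kW} and $1-w_r=\int_0^\infty e^{-s}v^U_{sr^2}\,ds\ge e^{-1}v^U_{r^2}$.

\medskip

The next lemma takes the place of slow variation. Note that it holds at every scale below $r$.

\begin{lem}\label{lem:density}
For $0<\sigma\le r$ and $0<\theta\le1$,
$$
\big|\{z'\in B(z,\sigma)\,;\,W(z',r)>\theta\}\big|\le C\theta^{-1}\,W(z,4r)\,|B(z,\sigma)|.
$$
\end{lem}

\paragraph{\bf Proof} Let $U=V\one_{B(z,2r)}$. For $z'\in B(z,r)$, the number $W(z',r)$ is the same for $U$ and for $V$. So item 1 of Lemma \ref{lem:wiener} gives $v^U_{r^2}\ge c\theta$ on the set in question. By \eqref{eq:super} and item 2,
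$$
\av_{B(z,\sigma)}v^U_{r^2}\le Cv^U_{4r^2}(z)\le CW(z,4r).
$$
Apply Chebyshev's inequality.

\section{A global Fefferman-Phong inequality}

We prove \eqref{eq:FP} for bounded $V$ and all $u\in H^1(\RR^n)$. Start from the identity
$$
v_{r^2}(z)u(z)=\big(u-e^{-r^2H}u\big)(z)+\int p_{r^2}(z,z')\big(u(z')-u(z)\big)\,dz'.
$$
Let $M$ be the Hardy-Littlewood maximal operator. For almost every $z$ and all $s>0$, we have $\av_{B(z,s)}|u-u(z)|\le CsM|\nabla u|(z)$. By \eqref{eq:gauss}, the last integral is therefore at most $CrM|\nabla u|(z)$ in absolute value.

If $r>R(z)$, then $W(z,100r)>\delta$, and $v_{r^2}(z)\ge c\delta$ by Lemma \ref{lem:wiener}. Hence
$$
c\delta\,|u(z)|\le\big|u-e^{-r^2H}u\big|(z)+CrM|\nabla u|(z),\qquad r>R(z).
$$
When $R(z)<\infty$, square this and integrate over $R(z)<r<2R(z)$ against $dr/r^3$. We get
$$
\delta^2\,\frac{u(z)^2}{R(z)^2}\le C\int_0^\infty\big|u-e^{-r^2H}u\big|^2(z)\,\frac{dr}{r^3}+C\big(M|\nabla u|(z)\big)^2.
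$$
By the spectral theorem, the first term on the right has integral $CQ(u)$ over $\RR^n$. The maximal theorem handles the second, and \eqref{eq:FP} follows.

\section{Chains}

Let $\ell<\infty$. For an $\ell$-chain $z_0,\dots,z_N$, we write
$$
\rho_i=\min(R(z_i),\ell),\qquad r_i=\min(\rho_{i-1},\rho_i).
$$
Its \emph{length} is $\Lambda=\sum_i|z_i-z_{i-1}|/r_i$, so that $\Lambda\le N$. A \emph{subchain} is an $\ell$-chain obtained by deleting points other than the two ends.

\begin{lem}\label{lem:chain}
Consider an $\ell$-chain of length $\Lambda$ whose last point satisfies $R\ge\ell$.
\begin{enumerate}
\item It has a subchain of length at most $\Lambda$ along which
$$
\sum_i\log_+(\rho_i/\rho_{i+1})\le\Lambda.
$$
\item It has a subchain with at most $1+12\Lambda+4\log(\ell/\rho_0)$ steps.
\end{enumerate}
\end{lem}

\paragraph{\bf Proof} Among the subchains of length at most $\Lambda$, take one with the fewest points, and relabel it. Suppose that $k\ge i+2$ and that $\rho_j\le\min(\rho_i,\rho_k)$ for $i<j<k$. Then
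\begin{equation}\label{eq:noshort}
|z_i-z_k|>\min(\rho_i,\rho_k).
\end{equation}
Otherwise we could delete the points between $z_i$ and $z_k$. This would not increase the length, because $r_j\le\min(\rho_i,\rho_k)$ for $i<j\le k$.

For $0<\sigma\le\ell$, let $b(\sigma)$ be the number of $i$ such that $\rho_i\ge\sigma>\rho_{i+1}$. For such an $i$, let $k$ be the first index after $i$ with $\rho_k\ge\sigma$. It exists by our assumption on the last point. By \eqref{eq:noshort}, the steps from $z_i$ to $z_k$ cover a distance greater than $\sigma$, and each has $r_j<\sigma$. Different values of $i$ give disjoint sets of steps. Thus
$$
b(\sigma)\le\frac1\sigma\sum_{j\,:\,r_j<\sigma}|z_j-z_{j-1}|,
$$
and
$$
\sum_i\log_+\frac{\rho_i}{\rho_{i+1}}=\int_0^\ell b(\sigma)\,\frac{d\sigma}\sigma\le\sum_j\frac{|z_j-z_{j-1}|}{r_j}\le\Lambda.
$$
This is item 1.

Give the $j$th step of this subchain the weight $|z_j-z_{j-1}|/r_j+|\log(\rho_j/\rho_{j-1})|$. By item 1, the total weight is at most $3\Lambda+\log(\ell/\rho_0)$. A block of consecutive steps of total weight at most $1/2$ can be replaced by one step. Indeed, the $\rho_j$ in the block lie within a factor $e^{1/2}$ of each other, so the distance covered is at most $\frac12e^{1/2}\min\rho_j<\min\rho_j$.

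Going from left to right, cut the subchain into maximal blocks of this kind, a step of weight above $1/2$ forming a block by itself. Two consecutive blocks have total weight above $1/2$. This gives item 2.

\section{The lower bound}

\begin{lem}\label{lem:near}
There is $\delta_1\in(0,1]$, depending only on $n$ and $\mu$, with the following property. If $|z-z'|\le2r$ and both $W(z,10r)$ and $W(z',10r)$ are at most $\delta_1$, then
$$
p_s(z,z')\ge c\,r^{-n}\qquad\text{for }r^2/4\le s\le r^2.
$$
\end{lem}

\paragraph{\bf Proof} Let $B=B(z,3r)$ and $U=V\one_B$. Keeping in \eqref{eq:FK} only the paths that stay in $B$, we see that $p_s\ge p_s^B-(p^0_s-p^U_s)$. The semigroup property and Lemma \ref{lem:wiener} give
$$
(p^0_s-p^U_s)(z,z')\le Cs^{-n/2}\big(v^U_{s/2}(z)+v^U_{s/2}(z')\big)\le C\delta_1r^{-n},
$$
where we used $U\le V\one_{B(z',5r)}$ at the point $z'$. Now use \eqref{eq:dirichlet} and take $\delta_1$ small.

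\medskip

By Lemma \ref{lem:density}, we can fix $\delta_0\le\delta_1/2$ so that the following holds. If $W(z,100\rho)\le2\delta_0$ and $0<\sigma\le\rho$, then the set
$$
S(z,\sigma,\rho)=\{z'\in B(z,\sigma)\,;\,W(z',25\rho)\le\delta_1\}
$$
occupies at least half of $B(z,\sigma)$.

\begin{pro}\label{pro:lower}
If $\delta\le2\delta_0$ and $0<\ell\le\sqrt t$, then
$$
p_t(x,y)\ge t^{-n/2}\exp\bigg(-C\Big(\frac t{\ell^2}+\frac{\ell^2N_\ell(x,y)^2}t\Big)\bigg).
$$
\end{pro}

\paragraph{\bf Proof} Take an $\ell$-chain from $x$ to $y$, with $N=N_\ell(x,y)$ steps, containing a point $z_*$ where $R\ge\ell$. Let $S_*=S(z_*,\ell/2,\ell)$. Any $s\ge\ell^2/4$ is a sum of at most $4s/\ell^2$ numbers in $[\ell^2/4,\ell^2]$. Hence Lemma \ref{lem:near} and the semigroup property give
\begin{equation}\label{eq:wait}
p_s(z,z')\ge\ell^{-n}e^{-Cs/\ell^2},\qquad z,z'\in S_*,\quad s\ge\ell^2/4.
\end{equation}

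We next carry heat from $x$ to $S_*$. Set $F_x(s)=\int_{S_*}p_s(x,z)\,dz$. Apply item 1 of Lemma \ref{lem:chain} to the part of the chain between $x$ and $z_*$. We obtain $x=z_0,\dots,z_k=z_*$ with $k\le N$, and we append $z_{k+1}=z_*$, so that $r_{k+1}=\ell$. Put $S_0=\{x\}$, $S_{k+1}=S_*$, and
$$
S_i=S\big(z_i,\tfrac12\min(r_i,r_{i+1}),\rho_i\big),\qquad1\le i\le k.
$$
For $z\in S_{i-1}$ and $z'\in S_i$, Lemma \ref{lem:near} gives $p_{r_i^2}(z,z')\ge c\,r_i^{-n}$. Let $T=\sum_ir_i^2\le(N+1)\ell^2$. Since $r_i/r_{i+1}\le\max(1,\rho_i/\rho_{i+1})$, we find
\begin{equation}\label{eq:FT}
F_x(T)\ge\prod_{i=1}^{k+1}c\,r_i^{-n}|S_i|\ge c^{k+1}\exp\Big(-n\sum_{i=1}^k\log_+\frac{\rho_i}{\rho_{i+1}}\Big)\ge e^{-C(N+1)}.
\end{equation}

The time $T$ may be too long, and we claim that there is $s_x\le t/4$ with
\begin{equation}\label{eq:fast}
F_x(s_x)\ge\exp\big(-C(N+1)-C(N+1)^2\ell^2/t\big).
\end{equation}
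If $T\le t/4$, take $s_x=T$. Otherwise let $a=t/8$. The formula
$$
F_x(a+w)=\big\langle e^{-wH}p_a(x,\cdot),\one_{S_*}\big\rangle
$$
defines an analytic function in $\operatorname{Re}w>0$, continuous up to the boundary. It is bounded by $Ct^{-n/4}\ell^{n/2}\le C$. In this half-plane slit along $[0,a]$, the harmonic measure of the slit at the point $T-a$ is
$$
\omega=\frac2\pi\arcsin\frac a{T-a}\ge\frac{ct}T,
$$
as one sees from the map $w\mapsto\sqrt{w^2-a^2}$. Since $\log|F_x|$ is subharmonic,
$$
F_x(T)/C\le\Big(\max_{[a,2a]}F_x/C\Big)^\omega.
$$
Together with \eqref{eq:FT}, this proves \eqref{eq:fast}.

The same argument gives $s_y\le t/4$ for $y$. As $t-s_x-s_y\ge\ell^2/2$, \eqref{eq:wait} yields
$$
p_t(x,y)\ge F_x(s_x)\,F_y(s_y)\,\ell^{-n}e^{-Ct/\ell^2}.
$$
It remains to use $\ell^2\le t$ and $2N\le t/\ell^2+\ell^2N^2/t$.

\section{The upper bound}

In this section $\delta\in(0,1]$ is fixed, and constants may depend on it.

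\subsection{One stage}

\begin{lem}\label{lem:stage}
There are $\ep\in(0,\delta]$ and $\eta_0,C_0>0$ such that, if $W(z,400r)\le\ep$, then
$$
\int p_{r^2}(z,z')\,e^{\eta_0d_r(z,z')}\,dz'\le C_0.
$$
\end{lem}

\paragraph{\bf Proof} Let $S=\{z'\in B(z,r)\,;\,R(z')\ge r\}$. Then $z\in S$, and Lemma \ref{lem:density} gives
\begin{equation}\label{eq:dens}
|B(z,\sigma)\setminus S|\le C\ep\,|B(z,\sigma)|,\qquad0<\sigma\le r.
\end{equation}
Let $\rho=\min(R,r)$, and let $\psi(z')$ be the infimum of the lengths of the $r$-chains from $z'$ to a point of $S$. Then $\psi=0$ on $S$ and $\psi(z')\ge|z'-z|/r-1$. For nearby points,
$$
|\psi(z')-\psi(z'')|\le\frac{|z'-z''|}{\min(\rho(z'),\rho(z''))}.
$$
So $\psi$ is Lipschitz, and $|\nabla\psi|\le1/\rho$ wherever $\psi$ is differentiable and $\rho$ is approximately continuous, that is, almost everywhere.

For $K\ge1$, put $E=\{\psi\ge K\}$ and $E'=\{R\le e^{-K}r\}$. If $z'\notin E\cup E'$, then item 2 of Lemma \ref{lem:chain} joins $z'$ to $S$ in at most $1+16K$ steps. One more step leads to $z$. It is therefore enough to prove
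\begin{equation}\label{eq:tail}
\int_{E\cup E'}p_{r^2}(z,z')\,dz'\le Ce^{-cK}.
\end{equation}

We begin with $E'$. The function $g=p_{r^2}(z,\cdot)$ satisfies
$$
Q(g)\le Cr^{-2}\|p_{r^2/2}(z,\cdot)\|_2^2\le Cr^{-n-2}.
$$
By \eqref{eq:FP}, $\int_{E'}g^2\le Ce^{-2K}r^{-n}$. Using the Cauchy-Schwarz inequality in $B(z,Kr)$ and \eqref{eq:gauss} outside, we get $\int_{E'}g\le CK^{n/2}e^{-K}+Ce^{-cK^2}$.

We turn to $E$. Let $f_s=e^{-sH}\one_E$, so that $0\le f_s\le1$. We have to bound $f_{r^2}(z)$. If $\phi$ is bounded and Lipschitz with $|\nabla\phi|\le1/\rho$, and $h_s=e^{-\gamma\phi}e^{-sH}h$ with $h\in L^2$, then
$$
\frac d{ds}\|h_s\|_2^2=-2Q(h_s)+2\gamma^2\int(A\nabla\phi\cdot\nabla\phi)\,h_s^2\le Cr^{-2}\|h_s\|_2^2.
$$
The inequality follows from \eqref{eq:FP} and $\rho^{-2}\le R^{-2}+r^{-2}$, once $\gamma>0$ is fixed small enough. Take $\phi=\min(\psi,j)$ and $h=\one_{E\cap\{\psi\le j\}}$, and let $j\to\infty$. This gives
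\begin{equation}\label{eq:davies}
\int_Sf_s^2\le C\int_Ee^{-2\gamma\psi}\le Ce^{-\gamma K}r^n,\qquad0<s\le r^2.
\end{equation}

This estimate says nothing about $f_s$ outside $S$, so we pass to the point $z$ by iteration. Let $Z^k=(r^2-4^{-k}r^2,r^2]\times B(z,2^{-k}r)$ and $a_k=\sup_{Z^k}f^2\le1$. Apply \eqref{eq:moser} in $Z^k$, using \eqref{eq:davies} on $S$ and \eqref{eq:dens} off $S$:
$$
a_{k+1}\le C2^{kn}e^{-\gamma K}+C\ep\,a_k.
$$
Fix $\ep$ so that $C\ep\le1/2$. By induction,
$$
f_{r^2}(z)^2\le a_k\le2^{-k}+C2^{kn}e^{-\gamma K}.
$$
Choosing $k$ to be the integer part of $\gamma K/(n+1)$ proves \eqref{eq:tail}.

\subsection{Iteration}

\begin{pro}\label{pro:upper}
For $0<\ell\le\sqrt t$,
\begin{equation}\label{eq:upper}
p_t(x,y)\le Ct^{-n/2}\Big(e^{-ct/\ell^2}+e^{Ct/\ell^2-cN_\ell(x,y)}\Big).
\end{equation}
\end{pro}

\paragraph{\bf Proof} Let $r(z)$ be the largest $r\le\ell$ such that $W(z,400r)\le\ep$, and let $F=\{z\,;\,r(z)=\ell\}$. Note that $R\ge\ell$ on $F$, and that $\inf_z r(z)>0$ because $V$ is bounded. For $r\le\ell$ we have $d_\ell\le d_r$. Hence Lemma \ref{lem:stage} gives
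\begin{equation}\label{eq:s1}
\int p_s(z,z')\,e^{\eta_0d_\ell(z,z')}\,dz'\le C_0,\qquad0<s\le r(z)^2,
\end{equation}
and we may assume $C_0\ge1$.

If $z\notin F$, then $W(z,400r(z))=\ep$. By Lemma \ref{lem:wiener}, the mass of $p_{r(z)^2}(z,\cdot)$ is then at most $1-c_0$ for some $c_0>0$. H\"older's inequality now gives, for a small fixed $\eta\in(0,\eta_0)$,
\begin{equation}\label{eq:s2}
\int p_{r(z)^2}(z,z')\,e^{\eta d_\ell(z,z')}\,dz'\le(1-c_0)^{1-\eta/\eta_0}C_0^{\eta/\eta_0}\le e^{-\eta},\qquad z\notin F.
\end{equation}
Thus, outside $F$, the heat lost during a stage pays for the steps made in it.

We claim that for all $z$ and $s>0$,
\begin{align}
\Phi(s,z)&:=\int p_s(z,z')\,e^{\eta d_\ell(z,z')}\,dz'\le C_0^{1+s/\ell^2},\label{eq:c1}\\
\Psi(s,z)&:=\int p_s(z,z')\,dz'\le e^{\eta-\eta s/\ell^2}+e^{-\eta d_\ell(z,F)},\label{eq:c2}
\end{align}
where $d_\ell(z,\emptyset)=\infty$. We prove both by induction on the integer part of $s/\inf_z r(z)^2$. Write $r=r(z)$.

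If $s\le r^2$, then \eqref{eq:c1} follows from \eqref{eq:s1}. Otherwise, by the triangle inequality for $d_\ell$,
$$
\Phi(s,z)\le\int p_{r^2}(z,z')\,e^{\eta d_\ell(z,z')}\,\Phi(s-r^2,z')\,dz'.
$$
For $z\notin F$ we conclude by \eqref{eq:s2}. For $z\in F$ we conclude by \eqref{eq:s1}, since then $r=\ell$.

Inequality \eqref{eq:c2} is trivial if $s\le\ell^2$ or $z\in F$. Otherwise,
\begin{align*}
\Psi(s,z)&=\int p_{r^2}(z,z')\,\Psi(s-r^2,z')\,dz'\\
&\le\int p_{r^2}(z,z')\Big(e^{2\eta-\eta s/\ell^2}+e^{\eta d_\ell(z,z')-\eta d_\ell(z,F)}\Big)\,dz',
\end{align*}
and \eqref{eq:s2} completes the induction.

Let $N=N_\ell(x,y)$. Since $N\le2d_\ell(x,F)+d_\ell(x,y)$, one of these two distances is at least $N/3$. If it is $d_\ell(x,F)$, use $p_t(x,y)\le Ct^{-n/2}\Psi(t/2,x)$ and \eqref{eq:c2}. If it is $d_\ell(x,y)$, then every point is at distance at least $N/6$ from $x$ or from $y$. Therefore
$$
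p_t(x,y)=\int p_{t/2}(x,z)p_{t/2}(z,y)\,dz\le Ct^{-n/2}e^{-\eta N/6}\big(\Phi(t/2,x)+\Phi(t/2,y)\big),
$$
and \eqref{eq:c1} finishes the proof.

\section{Unbounded potentials and open sets}\label{sec:general}

We extend Propositions \ref{pro:lower} and \ref{pro:upper} and inequality \eqref{eq:FP} through the two limits in \eqref{eq:def}. A superscript indicates the potential to which a quantity refers.

\subsection{The inner limit}

Let $U\colon\RR^n\to[0,\infty]$ be measurable, $U_k=\min(U,k)$ and $p^U=\lim p^{U_k}$. Define $\kappa^U$, $R^U$ and $N_\ell^U$ with $\Omega=\RR^n$ and the convention $\infty\cdot0=0$. Since $R^{U_k}\ge R^U$, every chain for $U$ is a chain for $U_k$. So Proposition \ref{pro:lower} holds for $U$.

Next, let $z_k\to z$ and fix $s>0$. The minimizers for $\kappa^{U_k}(z_k,s)$ are bounded in $H^1(\RR^n)$. Passing to subsequences that converge weakly and almost everywhere, Fatou's lemma gives $\kappa^U(z,s)\le\liminf\kappa^{U_k}(z_k,s)$. A second use of Fatou's lemma, in $s$, shows that
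\begin{equation}\label{eq:usc}
\limsup_{k\to\infty}R^{U_k}(z_k)\le R^U(z).
\end{equation}
In particular $R^{U_k}$ decreases to $R^U$, and \eqref{eq:FP} holds for $U$.

Suppose that $N_\ell^{U_k}(x,y)$ stays bounded. Along a subsequence, minimal chains have a fixed number of steps and their points converge. By \eqref{eq:usc}, the limit is an $\ell$-chain for $U$ containing a point where $R^U\ge\ell$. Hence $N_\ell^{U_k}(x,y)$ increases to $N_\ell^U(x,y)$, and \eqref{eq:upper} holds for $U$.

\subsection{The outer limit}

Now take $U=V_j$. By definition, $\kappa^{V_j}$ decreases to $\kappa$. Also $R^{V_j}=0$ outside $K_j$, because there $\kappa^{V_j}(z,s)\ge|B(0,1)|$ for small $s$. Thus $R^{V_j}\le R$ everywhere, and $N_\ell^{V_j}\ge N_\ell$. This gives \eqref{eq:upper} for $p_t$. Taking $j$ so large that $K_j$ contains the support of $u$, it also gives Theorem \ref{th:3}.

For the lower bound, let $\delta\le\delta_0$ and take a chain that realizes $N_\ell(x,y)<\infty$. A point where $R=0$ can only be followed or preceded by itself. So $R>0$ along the chain, and its points $z_i$ lie in $\Omega$. For large $j$, $\kappa^{V_j}(z_i,s)=\kappa(z_i,s)$ for all $s$ below a fixed positive number. Moreover $\kappa^{V_j}\le C(n)$. By dominated convergence,
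$$
W^{V_j}(z_i,100\rho_i)\longrightarrow W(z_i,100\rho_i)\le\delta.
$$
For large $j$, our chain is therefore admissible for $V_j$ with the threshold $2\delta$. As $p_t\ge p_t^{V_j}$, the inequality of Proposition \ref{pro:lower} holds for $p_t$.

\medskip

\paragraph{\bf Proof of Theorem \ref{th:1}} The lower bound follows by optimizing over $\ell$. For the upper bound, write $D=D(t,x,y)$. With the constants of \eqref{eq:upper}, fix $\theta\in(0,1/2]$ such that $c\sqrt{\theta/2}\ge2C\theta$.

If $D<1/\theta$, then \eqref{eq:gauss} suffices. If $1/\theta\le D<\infty$, define $\ell\le\sqrt t$ by $t/\ell^2=\theta D$. The definition of $D$ gives $D\le\theta D+N_\ell^2/(\theta D)$, so $N_\ell\ge\sqrt{\theta/2}\,D$. Both terms in \eqref{eq:upper} are then at most $e^{-c'D}$. If $D=\infty$, then $N_\ell=\infty$ for all $\ell\le\sqrt t$, and we let $\ell\to0$ in \eqref{eq:upper}.

\medskip

\paragraph{\bf Proof of Corollary \ref{cor:1}} Use the threshold $\delta_0$ for $H$ and $\delta_0/\mu$ for $H'$. Since $\kappa'\ge\kappa/\mu$, we have $R'\le R$ and $D'\ge D$. Combine the upper bound for $p'_t$ with the lower bound for $p_t$.

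\section{Green functions}

We prove Theorem \ref{th:2}. Write $d=d(x,y)\ge1$. For all $t$ and $\ell$, we have $t/\ell^2+\ell^2N_\ell^2/t\ge2N_\ell\ge2d$. The geometric mean of \eqref{eq:gauss} and \eqref{eq:main} thus gives
$$
p_t(x,y)\le Ce^{-cd}\,t^{-n/2}e^{-c|x-y|^2/t}.
$$
The upper bound follows by integration in $t$.

For the lower bound we may assume $d<\infty$. Let $z_0,\dots,z_d$ be a chain from $x$ to $y$ with the least number of steps, and let $\ell$ be the size of its longest step. It is an $\ell$-chain and contains a point where $R\ge\ell$. Hence $D(t,x,y)\le3d$ for $d\ell^2\le t\le2d\ell^2$, and
$$
G(x,y)\ge c\,(d\ell^2)^{1-n/2}e^{-Cd}.
$$
It remains to show that $\ell\le2e^{2d}|x-y|$.

Let $2|x-y|<\sigma<\ell$, and let $i$ and $k$ be the first and last indices at which $R\ge\sigma$. The longest step lies between them. We have $|z_i-z_k|>\sigma$: if $k=i+1$, this distance is $\ell$, and if $k\ge i+2$, it follows from minimality. Every step before $z_i$ or after $z_k$ has an end where $R<\sigma$, so its size $s_j=|z_j-z_{j-1}|$ is less than $\sigma$. By the triangle inequality,
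$$
\frac\sigma2\le|z_i-z_k|-|x-y|\le\sum_{j\,:\,s_j<\sigma}s_j.
$$
Divide by $\sigma^2$ and integrate over $2|x-y|<\sigma<\ell$. This gives $\frac12\log\big(\ell/(2|x-y|)\big)\le d$, as required.

\section{The case of $A_\infty$ weights}

Let $\Omega=\RR^n$, $V\in A_\infty$ and $a(z,r)=r^2\av_{B(z,r)}V$.

\begin{pro}\label{pro:Ainfty}
With constants depending only on $n$ and the $A_\infty$ constant of $V$,
$$
c\min(1,a(z,r))\le\kappa(z,r)\le C\min(1,a(z,r)).
$$
\end{pro}

\paragraph{\bf Proof} For the upper bound, take for $f$ either $0$ or a cutoff function equal to $1$ on $B(z,r)$.

For the lower bound, we may assume $0\le f\le1$. Let $I$ be the cube inscribed in $B(z,r)$. If $\av_If^2\ge1/4$, there is nothing to prove. Otherwise $u=1-f$ satisfies $\av_Iu^2\ge1/4$. Lemma 2.1 of \cite{AB} contains the inequality
$$
\int_I|\nabla u|^2+Vu^2\ge c\min\big(r^{-2},\av_IV\big)\int_Iu^2
$$
for $u\in C^1$, and it extends to our $u$ by approximation. Since $V$ is doubling, the result follows.

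\medskip

\paragraph{\bf Proof of Corollary \ref{cor:2}} By doubling, $a(z,s_0)>1$ implies $a(z,s)\ge c$ for $s_0/2\le s\le s_0$. So if $W(z,r)$ is small, then $a(z,s)\le1$ for all $s\le r$, and $W(z,r)$ is comparable to $\int_0^ra(z,s)\,ds/s$. For small $\delta$, it follows that $\widetilde R$ lies between the radii $R$ defined with the thresholds $\delta/C$ and $C\delta$. The quantities $D$ and $d$ decrease when the radius function increases. Apply the upper bounds and \eqref{eq:FP} with the first threshold, and the lower bounds with the second.

\begin{rem}
If $n\ge3$ and $V\in B_q$ with $q>n/2$, then $a(z,s)\le C(s/r)^{2-n/q}a(z,r)$ for $s\le r$. Hence $\widetilde R$ is comparable to $1/m$. As $m$ varies slowly \cite{Sh1}, $d$ is comparable to $1+d_m$, and Theorem \ref{th:2} reduces to \eqref{eq:shen}. The case $q=n/2$ follows by self-improvement of $B_q$.
\end{rem}

\begin{rem}\label{rem:agmon}
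Let $n\ge3$ and $V=\alpha|x|^{-2}$, with $\alpha$ small compared to $\delta$. By Proposition \ref{pro:Ainfty}, $\kappa(z,s)$ is comparable to $\alpha\min(1,s^2/|z|^2)$. By scaling, $R(z)=\lambda|z|$, where $\log\lambda$ is comparable to $\delta/\alpha$. For $|x|<|y|$ on the same ray, $d(x,y)$ is comparable to $1+(\alpha/\delta)\log(|y|/|x|)$. The Agmon distance of $1/R$ is only $\lambda^{-1}\log(|y|/|x|)$. So Theorem \ref{th:2} would fail, with uniform constants, for that distance.
\end{rem}

\begin{thebibliography}{ADFJM}

\bibitem[An]{An} A. Ancona, On strong barriers and an inequality of Hardy for domains in $\RR^n$, \emph{J. London Math. Soc.} 34 (1986), 274--290.

\bibitem[ADFJM]{ADFJM} D. Arnold, G. David, M. Filoche, D. Jerison and S. Mayboroda, Localization of eigenfunctions via an effective potential, \emph{Comm. Partial Differential Equations} 44 (2019), 1186--1216.

\bibitem[Ar]{Ar} D. G. Aronson, Bounds for the fundamental solution of a parabolic equation, \emph{Bull. Amer. Math. Soc.} 73 (1967), 890--896.

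\bibitem[AB]{AB} P. Auscher and B. Ben Ali, Maximal inequalities and Riesz transform estimates on $L^p$ spaces for Schr\"odinger operators with nonnegative potentials, \emph{Ann. Inst. Fourier} 57 (2007), 1975--2013.

\bibitem[BK]{BK} M. Baraniewicz and K. Kaleta, Integral kernels of Schr\"odinger semigroups with nonnegative locally bounded potentials, \emph{Studia Math.} 275 (2024).

\bibitem[BDS]{BDS} K. Bogdan, J. Dziuba\'nski and K. Szczypkowski, Sharp Gaussian estimates for heat kernels of Schr\"odinger operators, \emph{Integral Equations Operator Theory} 91 (2019).

\bibitem[CW]{CW} X. Chen and J. Wang, Two-sided heat kernel estimates for Schr\"odinger operators with unbounded potentials, \emph{Ann. Probab.} 52 (2024).

\bibitem[CS]{CS} T. Coulhon and A. Sikora, Gaussian heat kernel upper bounds via the Phragm\'en-Lindel\"of theorem, \emph{Proc. London Math. Soc.} 96 (2008), 507--544.

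\bibitem[DM]{DM} G. Dal Maso and U. Mosco, Wiener criteria and energy decay for relaxed Dirichlet problems, \emph{Arch. Rational Mech. Anal.} 95 (1986), 345--387.

\bibitem[Da]{Da} E. B. Davies, \emph{Heat kernels and spectral theory}, Cambridge University Press, 1989.

\bibitem[FS]{FS} E. Fabes and D. Stroock, A new proof of Moser's parabolic Harnack inequality using the old ideas of Nash, \emph{Arch. Rational Mech. Anal.} 96 (1986), 327--338.

\bibitem[GS]{GS} P. Gyrya and L. Saloff-Coste, \emph{Neumann and Dirichlet heat kernels in inner uniform domains}, Ast\'erisque 336 (2011).

\bibitem[Ha]{Ha} P. Haj{\l}asz, Pointwise Hardy inequalities, \emph{Proc. Amer. Math. Soc.} 127 (1999), 417--423.

\bibitem[Ku]{Ku} K. Kurata, An estimate on the heat kernel of magnetic Schr\"odinger operators and uniformly elliptic operators with non-negative potentials, \emph{J. London Math. Soc.} 62 (2000), 885--903.

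\bibitem[MP]{MP} S. Mayboroda and B. Poggi, Exponential decay estimates for fundamental solutions of Schr\"odinger-type operators, \emph{Trans. Amer. Math. Soc.} 372 (2019), 4313--4357.

\bibitem[Ma]{Ma} V. Maz'ya, \emph{Sobolev spaces with applications to elliptic partial differential equations}, second edition, Springer, 2011.

\bibitem[MS]{MS} V. Maz'ya and M. Shubin, Discreteness of spectrum and positivity criteria for Schr\"odinger operators, \emph{Ann. of Math.} 162 (2005), 919--942.

\bibitem[Mo]{Mo} J. Moser, A Harnack inequality for parabolic differential equations, \emph{Comm. Pure Appl. Math.} 17 (1964), 101--134.

\bibitem[RT]{RT} A. Raich and M. Tinker, Schr\"odinger operators with $A_\infty$ potentials, \emph{Potential Anal.} 45 (2016), 387--402.

\bibitem[Sh1]{Sh1} Z. Shen, $L^p$ estimates for Schr\"odinger operators with certain potentials, \emph{Ann. Inst. Fourier} 45 (1995), 513--546.

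\bibitem[Sh2]{Sh2} Z. Shen, On fundamental solutions of generalized Schr\"odinger operators, \emph{J. Funct. Anal.} 167 (1999), 521--564.

\bibitem[Si]{Si} B. Simon, A canonical decomposition for quadratic forms with applications to monotone convergence theorems, \emph{J. Funct. Anal.} 28 (1978), 377--385.

\bibitem[Z]{Z} Q. S. Zhang, Large time behavior of Schr\"odinger heat kernels and applications, \emph{Comm. Math. Phys.} 210 (2000), 371--398.

\end{thebibliography}

\end{document}
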